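\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\def\End{\mathrm{End}}
\def\ad{\mathop{\mathrm{ad}}\nolimits}
\def\fa{\mathfrak{a}}\def\fd{\mathfrak{d}}\def\ff{\mathfrak{f}}\def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fs{\mathfrak{s}}
\def\cW{\mathcal{W}}\def\cZ{\mathcal{Z}}

\begin{document}

\begin{center} {\Large Rota-Baxter operators with nilpotent descendent algebra\\[1mm] and Kegel's problem for Lie rings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
We prove that for every $c$ there is a number $d$ such that $2^dL^{(d)}=0$ for every Lie ring $L$ that is a sum of two subrings of nilpotency class at most $c$. In particular, over a field of characteristic different from 2, a sum of two nilpotent Lie algebras of any dimension is solvable. This settles a problem posed by Kegel in 1963. In characteristic 2, where non-solvable examples are known, we prove that such a sum satisfies a non-trivial identity, which answers a question of Zusmanovich. The results apply to Rota-Baxter Lie algebras and post-Lie algebras with nilpotent descendent algebra.
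\end{abstract}

\section{Introduction}

A linear map $R$ on a Lie algebra $\fg$ is a Rota-Baxter operator of weight 1 if
$$
[R(x),R(y)]=R(\{x,y\}),\qquad\text{where}\quad \{x,y\}=[R(x),y]+[x,R(y)]+[x,y].
$$
The product $\{,\}$ is then a second Lie bracket, and $(\fg,\{,\})$ is called the descendent Lie algebra. These operators come from the classical Yang-Baxter equation \cite{STS}. They were carried over to groups by L. Guo, H. Lang and Y. Sheng \cite{GLY} and to cocommutative Hopf algebras by M. Goncharov \cite{G}, together with the notions of the descendent group and the descendent Hopf algebra.

In each setting one would like to know how far the descendent object controls the original one. This is a question about factorizations. Indeed, $R$ and $R+id$ are homomorphisms from the descendent algebra to $\fg$, and $\fg$ is the sum of their images. Conversely, a decomposition $\fg=A\oplus B$ into subalgebras gives an operator with descendent algebra $A\times B$. By the argument of N. It\^o \cite{Ito}, an abelian descendent algebra forces $\fg$ to be metabelian. The nilpotent case leads to an old problem.

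H. Wielandt \cite{Wi} and O. Kegel \cite{K61} proved that a finite product of two nilpotent groups is solvable. In 1963 Kegel \cite{K63} asked whether a Lie ring that is a sum of two nilpotent subrings is solvable. For finite-dimensional algebras this holds in characteristic 0 (M. Goto \cite{Goto}) and, after work of A.I. Kostrikin \cite{Kos}, in odd characteristic (V.V. Panyukov \cite{Pa}, and P. Zusmanovich \cite{Z91} for $p>5$). The corresponding statement for finite-dimensional post-Lie algebras of characteristic 0 is in \cite{BDV}, and the question of bounding the derived length is discussed in \cite{Bu}. In characteristic 2 there is a counterexample of A.P. Petravchuk \cite{Pe}. Recently it was used in \cite{LNG} to construct 2-groups of unbounded derived length that are products of subgroups of class at most 2.

The infinite-dimensional case is surveyed in \cite[Section 2]{Z16}. As a first step, it is asked there (Question 4) whether a sum of two nilpotent Lie algebras satisfies any non-trivial identity.

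In this paper we show that the prime 2 is the only obstruction. If a Lie ring $L$ is a sum of two subrings of class at most $c$, then $2^dL^{(d)}=0$, where $d$ depends only on $c$ (Theorem 1). So solvability holds in every odd characteristic, however small it is compared with the class, and the bound depends neither on the field nor on the dimension. In characteristic 2 we obtain a non-trivial identity (Theorem 2). We do not use the finite-dimensional results. The proof gives no explicit value of $d$, and it does not settle the analogous question for arbitrary finite groups of odd order.

The paper is organised as follows. In section 2 we construct minimal counterexamples and treat the case when one summand acts nilpotently. In section 3 we study two diagonalizable derivations, each of which annihilates one summand. An arbitrary sum has no such derivations, since all its elements may be ad-nilpotent. In section 4 we replace eigenvalues by formal weights and show that only finitely many of them matter. In section 5 we use this to construct a new algebra on which the two derivations exist. Section 6 contains the main theorems and their consequences for descendent algebras.

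\section{Basic properties of sums of two nilpotent subrings}

Throughout the paper $L=A+B$, where $A$ and $B$ are subrings of class at most $c$, $c\geq1$. If a subset $C$ of a Lie ring acts on a module $M$, then $C^nM$ is the span of all $c_1\cdots c_nv$ with $c_i\in C$, $v\in M$. We say that $C$ acts nilpotently if $C^nM=0$ for some $n$. The action on $L$ is the adjoint one. For an additive subgroup $Y$ we put $Y^{(0)}=Y$, $Y^{(i+1)}=[Y^{(i)},Y^{(i)}]$ and $Y'=Y^{(1)}$.

Consider Lie rings with a unary operation $Q$, not assumed to be additive, such that all commutators of length $c+1$ in the elements $Q(x)$ vanish, and so do those in the elements $x-Q(x)$. They form a variety $\mathcal V_c$. Every $L=A+B$ belongs to it if we choose $Q(x)\in B$ with $x-Q(x)\in A$.

Let $\mathcal F$ be the free ring of countable rank in a subvariety of $\mathcal V_c$, and let $\Sigma$ be the monoid of its endomorphisms. Let $L$ be the quotient of $\mathcal F$ by a $\Sigma$-invariant Lie ideal, which need not be compatible with $Q$. Then $\Sigma$ acts on $L=A+B$, where $A$ and $B$ are generated by the images of the elements $x-Q(x)$ and $Q(x)$. A $\Sigma$-subgroup is a $\Sigma$-invariant additive subgroup. It is of {\it finite type} if it is spanned by finitely many $\Sigma$-orbits.

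Any two elements of $\mathcal F$ can be rewritten in disjoint sets of variables, and then substitutions can be made in them independently. This has two consequences for $\Sigma$-subgroups $V_1,V_2$. If both are of finite type, then so is $[V_1,V_2]$. Also, $\{u\mid [u,V_1]\subset V_2\}$ is a $\Sigma$-subgroup, and the same holds with any multilinear polynomial in place of the bracket.

{\bf Definition.} Such a quotient $L\neq0$ is called {\it critical} if every non-zero $\Sigma$-ideal of $L$ contains a $\Sigma$-ideal of finite type with zero centralizer.

{\bf Lemma 1.} Let $\mathcal S$ be a non-empty family of non-zero $\Sigma$-ideals of finite type of $\mathcal F$ such that $[S_1,S_2]$ contains a member of $\mathcal S$ for all $S_1,S_2\in\mathcal S$. Then $\mathcal F$ has a critical quotient in which every member of $\mathcal S$ has zero centralizer and every non-zero $\Sigma$-ideal contains a member of $\mathcal S$.

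{\bf Proof.} By Zorn's lemma there is a $\Sigma$-ideal that is maximal among those containing no member of $\mathcal S$. Take the quotient by it. A non-zero centralizer of $S_1$ would contain some $S_2$, which is impossible since $[S_1,S_2]\neq0$.

A descending sequence of $\Sigma$-subgroups $V_N$ is an {\it ideal chain} if for every $N$ there is $N'$ with $[L,V_{N'}]\subset V_N$. The termwise bracket of two ideal chains is an ideal chain.

{\bf Lemma 2.} Let $L$ be critical.\\
(1) If all terms of an ideal chain are non-zero, then they have zero centralizers.\\
(2) If a $\Sigma$-subgroup $C$ does not act nilpotently on $L$, then $[L,C^NL]$ is an ideal chain with non-zero terms, and every $C^NL$ has zero centralizer.

{\bf Proof.} (1) The union of the centralizers of the $V_N$ is a $\Sigma$-ideal. If it is non-zero, then it contains an ideal $S$ of finite type with zero centralizer. Being of finite type, $S$ centralizes a single $V_N$. Hence $V_N=0$.

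(2) Applying the equality $[x,tu]=t[x,u]-[tx,u]$, $t\in C$, $2N$ times, we get
$$
[L,C^{3N}L]\subset C^NL+[C^NL,C^NL].
$$
Therefore $[L,[L,C^{3N}L]]\subset[L,C^NL]$, and the centralizer of $C^NL$ centralizes $[L,C^{3N}L]$. Since $[L,C^NL]\supset C^{N+1}L\neq0$, we can apply (1).

The next lemma is Kegel's argument for associative rings \cite{K63}.

{\bf Lemma 3.} If a Lie ring $U$ is a sum of subrings $U_1$ and $U_2$ that act nilpotently on a $U$-module, then $U$ acts nilpotently on it.

{\bf Proof.} We work in an associative unital ring $\mathcal U$ generated by an image of $U$, in which $U_1^m=U_2^n=0$, and use induction on $m+n$. We may assume $m,n>1$. Reordering products gives $\mathcal UU\mathcal U\subset U_2\mathcal U+\mathcal UU_1$, so $U_2^{n-1}\mathcal UU\mathcal UU_1^{m-1}=0$. By induction, a power of $U$ lies in the ideal generated by $U_2^{n-1}$ and in the ideal generated by $U_1^{m-1}$. Thus a power of $U$ is zero.

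{\bf Proposition 1.} If $L$ is critical, then neither $A$ nor $B$ acts nilpotently on $L$.

{\bf Proof.} Call a $\Sigma$-subgroup {\it small} if all its $\Sigma$-subgroups of finite type act nilpotently on $L$. Suppose that $B$ acts nilpotently, and let $U\supset B$ be a maximal small $\Sigma$-subring. The ring $L$ is of finite type and has zero centre, so $U\neq L$. We have $U=(A\cap U)+B$, and both summands act nilpotently on $L/U\cong A/(A\cap U)$. By Lemma 3, the normalizer of $U$ is larger than $U$. It equals $U+C$, where $C$ is its intersection with $A$.

Suppose that $C$ is small. Let $U_1\subset U$ and $C_1\subset C$ be of finite type. Then $U_2=\sum_{i\geq0} C_1^iU_1\subset U$ is a finite sum, so it is of finite type and acts nilpotently. The subgroups $U_2^iL$ are $C_1$-invariant, so $U_2+C_1$ acts nilpotently. Thus $U+C$ is small, contrary to the choice of $U$.

Hence some $C_1\subset C$ of finite type does not act nilpotently. But $C_1^cL=C_1^c(A+U)\subset U$ is of finite type. So it acts nilpotently and has a non-zero centralizer. This contradicts Lemma 2.

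{\bf Corollary 1.} If $L=A+B$ is any Lie ring in which one of the two nilpotent summands acts nilpotently, then $L$ is solvable.

{\bf Proof.} Otherwise apply Lemma 1 to the family $\{\mathcal F^{(d)}\}$ in the subvariety given by a suitable identity $\ad Q(x_1)\cdots\ad Q(x_n)=0$. The result contradicts Proposition 1.

\section{Two diagonalizable derivations}

In this section the characteristic of the ground field is not 2. Suppose that $z$ centralizes $A$ and $w$ centralizes $B$. If $x=a+b$, then $[b,z]=[x,z]$ and $[b,w]=0$. So for $x$ in the subalgebra generated by $z$ and $w$, the element $b$ normalizes this subalgebra. For groups, this kind of observation goes back to \cite{Wi}. It leads to the following situation.

{\bf Lemma 4.} Let a Lie algebra $\ff$ be generated by $z$ and $w$, where $\ad z$ and $\ad w$ are diagonalizable with finitely many eigenvalues. Suppose that for every $x\in\ff$ there is a derivation $D_x$ with $D_xz=[x,z]$, $D_xw=0$, and put $E_x=\ad x-D_x$. Suppose that the $D_x$ generate a nilpotent Lie algebra, and so do the $E_x$. Then $\ff'$ is finite-dimensional and is generated by elements $x$ with $E_xx=x$.

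{\bf Proof.} We have $[D_x,D_y]=D_u$, where $u=D_xy-D_yx-[x,y]$ is the Ihara bracket. So the $D_x$ form a Lie algebra $\mathcal D$, which commutes with $\ad w$. Similarly, the $E_x$ form a Lie algebra $\mathcal E$, which commutes with $\ad z$. The sum $\mathcal X=\mathcal E+\mathcal D=\mathcal D+\ad\ff$ is a Lie algebra, and it acts on the quotient $\bar\ff$ of $\ff$ by its centre.

Write $V^z$ and $V^w$ for the kernels of $z$ and $w$ on a subquotient $V$ of $\ff$. By diagonalizability, taking these kernels commutes with passing to quotients. If $x\in\ff^z$, then $\ad x=E_x\in\mathcal E$. Hence $\mathcal E$ acts nilpotently on $\bar\ff^z$. Likewise $\mathcal D$ acts nilpotently on $\bar\ff^w$.

The space $\ff'/\ff''$ is generated by $[z,w]$ under the commuting operators $\ad z$ and $\ad w$. Since $[z,w]$ lies in the images of both operators on $\ff$, this space is finite-dimensional and both operators are invertible on it.

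Let us prove that $S=\bar\ff'$ is abelian. Since $\bar\ff/S'$ is finite-dimensional, $S'$ is finitely generated as an ideal of $\bar\ff$. If $S'\neq0$, we factor out a maximal $\mathcal X$-submodule of $S'$ and assume that $V=S'$ is an irreducible $\mathcal X$-module.

Suppose that $V^z\neq0$ and $V^w\neq0$. Then there are a vector $v\neq0$ with $\mathcal Ev=0$ and a functional $\mu\neq0$ with $\mu(\mathcal DV)=0$. From $U(\mathcal X)=U(\mathcal D)U(\mathcal E)$ we get $\mathcal XV=\mathcal XU(\mathcal X)v\subset\mathcal DV\neq V$. So $\mathcal XV=0$. Thus, by symmetry, we may assume that $V^z=0$ or $\mathcal XV=0$.

Let $\beta\neq0$ and let $\theta$ be the projection onto the $\beta$-eigenspace $S_\beta\subset S$ of $\ad w$. It is a polynomial in $\ad w$, so it commutes with $\mathcal D$. If $V^z=0$, then $\ad z$ is invertible on $S$ and $\mathcal Dz=S$. Choose $b\in\mathcal D$ with $bz=\theta z$. For all $b'\in\mathcal D$ we have
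$$
(b-\theta)(b'z)=bb'z-b'\theta z=[b,b']z.
$$
Therefore $b-\theta$ is nilpotent on $S$. If $\mathcal XV=0$, we make the same choice modulo $V$. The conclusion is the same, since $b$ and $\theta$ vanish on $V$.

So $b-1$ is nilpotent on $S_\beta$, and $b$ is nilpotent on the other eigenspaces of $\ad w$ in $S$. Let $\gamma\neq0$. Since $b$ is a derivation, $b-1$ or $b-2$ is nilpotent on $[S_\beta,S_\gamma]$. But this space lies in $S_{\beta+\gamma}$, where $b$ is nilpotent. As $2\neq0$, we get $[S_\beta,S_\gamma]=0$. Thus $\sum_{\beta\neq0}S_\beta$ is an abelian ideal. It contains $[z,w]$ and so equals $S$, a contradiction.

Now $\bar\ff'$ is abelian, and $[z,w]=\sum\bar x_i$ in $\bar\ff$, where the $\bar x_i$ are common eigenvectors of $\ad z$ and $\ad w$ with distinct pairs $(\alpha_i,\beta_i)$ of non-zero eigenvalues. They span $\bar\ff'$. Lift $\bar x_i$ to an eigenvector $x_i\in\ff'$ of $\ad z$. On $\bar\ff'$ the derivation $E_{x_i}$ commutes with $\ad z$ and $\ad w$, and
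$$
E_{x_i}[z,w]=[z,[x_i,w]]=-\alpha_i\beta_i\bar x_i.
$$
Hence $E_{x_i}x_i+\alpha_i\beta_ix_i$ is central. It lies in the $\alpha_i$-eigenspace of $\ad z$, so it is zero. After rescaling, $E_{x_i}x_i=x_i$. Finally, $\ff''$ is spanned by the $[x_i,x_j]$. It contains every element of $\ff'$ that is central in $\ff$, because $\ad z$ is invertible on $\ff'/\ff''$. The lemma is proved.

{\bf Lemma 5.} Let $a,x$ be operators on a vector space $V$ such that $[a,x]=x$ and $V=\ker a^c+\ker(a-x)^c$. Then $a^c(a-1)^c=0$.

{\bf Proof.} Put $b=a-x$ and $V_0=\ker a^c$. Then $(a-i)^cx^iV_0=0$. On the quotient of $V$ by $\sum_i x^iV_0$ the operator $b$ is nilpotent and $[b,x]=x$, so $x=0$ and $a$ is nilpotent there.

We claim that $\bigcap x^iV=0$. In characteristic 0, the space $V$ is the sum of generalized eigenspaces of $a$ with eigenvalues $0,1,2,\ldots$, and $x$ raises the eigenvalue by 1. In characteristic $p$, the operator $a^p-a$ is nilpotent, and by symmetry so is $b^p-b$. These two operators commute, and by Jacobson's formula their difference is $x^p$. So $x$ is nilpotent. This proves the claim.

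Suppose first that $x^3=0$, and put $e=1+x+x^2/2$. Then $b=eae^{-1}$, so $V=V_0+eV_0$. Write $u\in x^2V_0$ as $v+ev'$ with $v,v'\in V_0$. Comparing the components with eigenvalues $0,1,2$, we get $xv'=0$ and $u=x^2v'/2=0$. Thus $x^2=0$. In general we apply this to $V/x^3V$ and obtain $x^2V=x^3V$. By the claim, $x^2=0$. Hence $V=V_0+xV_0$, and the lemma follows.

\section{Weights of Lie monomials}

In this section and the next one, $L=A+B\neq0$ is an algebra over an algebraically closed field $k$ of any characteristic, with prime field $P$. We fix subalgebras $Z\subset A$ and $W\subset B$ such that $Z'$ and $W'$ act nilpotently on $L$. The following lemma allows us to treat long products of operators from $W$, or from $Z$, as if they commuted.

{\bf Lemma 6.} Let a unital algebra of operators $\mathcal A$ be generated by central elements and by a nilpotent Lie algebra $\fg$ such that $\fg'$ acts nilpotently. There is a number $K$ with the following property. Let $\Pi$ be a product of subspaces $C_1,\ldots,C_m$ of $\mathcal A$, each occurring at most $N$ times. Then every product in $\mathcal A$ that has $N+K$ factors from each $C_i$, all in different positions, lies in $\Pi\mathcal A\cap\mathcal A\Pi$.

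{\bf Proof.} Give degree $i-1$ to the $i$-th term of the lower central series of $\fg$. This defines a finite descending filtration of $\mathcal A$ with commutative associated graded algebra. Interchanging two adjacent factors of a product produces an extra term, in which these two factors are merged and the total degree is higher. This can be repeated only a bounded number of times before the extra term is zero. Each time at most two of the chosen factors are lost.

Let $\varphi:L^{\otimes n}\to L$ be a linear map. Mark a set $I$ of its arguments by $W$ and a disjoint set $J$ by $Z$. For $v\in P^I$ let $C_v$ be the space of operators $\sum_{i\in I}v_i(\ad t)_i$ on $L^{\otimes n}$, where $t\in W$ and the index $i$ shows the tensor factor. For $v\in P^J$ define $C_v$ in the same way with $t\in Z$. Let $\fa_v$ be the ideal generated by $C_v$ in the algebra generated by all these operators.

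{\bf Definition.} The map $\varphi$ {\it vanishes on} a set $\Theta\subset P^I\sqcup P^J$ if $\varphi\,\fa_{v_1}\cdots\fa_{v_N}=0$ for some $v_1,\ldots,v_N\in\Theta$, $N\geq0$, with repetitions allowed. A {\it weighting} is a linear map $\omega$ from $P^I$ to a vector space over $P$. The images of the basis vectors $e_i$ are the {\it weights} of the arguments. We say that $\varphi$ {\it vanishes at} $\omega$ if it vanishes on $(P^I\setminus\ker\omega)\sqcup(P^J\setminus0)$.

By Lemma 6, the order of the factors does not matter, and the ideals $\fa_v$ may be replaced by the spaces $C_v$. In particular, vanishing on $\Theta$ is not affected by marking further arguments. We will use three properties.

(W1) A sum of maps that vanish at $\omega$ vanishes at $\omega$.

(W2) Vanishing at a weighting is preserved if we replace the arguments marked by $W$ with Lie monomials of the same total weights, replace unmarked arguments with arbitrary monomials, and multiply the result by further monomials, keeping it multilinear. This holds because $W$ acts by derivations.

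(W3) If $\Theta\subset P^I$ and $\varphi$ does not vanish on $\Theta\sqcup(P^J\setminus0)$, then there is a weighting $\omega$ with $0\notin\omega(\Theta)$ at which $\varphi$ does not vanish.

To prove (W3), enlarge $\Theta$ to a maximal set with this property. If $u,v\in P^I\setminus\Theta$, then $\varphi\,\fd\,\fa_u^N=\varphi\,\fd\,\fa_v^N=0$ for some $N$ and some product $\fd$ of ideals indexed by $\Theta\sqcup(P^J\setminus0)$. Since $\fa_{su+tv}\subset\fa_u+\fa_v$ for $s,t\in P$, the complement of $\Theta$ is a subspace. We take it for $\ker\omega$.

The next lemma is a formal version of a selective nilpotency condition of the kind used in \cite{KMS}.

{\bf Lemma 7.} The monomial $\varphi=[x_c,\ldots,[x_1,x_0]\ldots]$, with all arguments marked by $W$, vanishes at every weighting in which no non-empty set of arguments has total weight zero.

{\bf Proof.} Choose a linear map $Q:L\to B$ with $(1-Q)L\subset A$. For $I\subset\{0,\ldots,c\}$ let $Q_I$ apply $Q$ to the arguments in $I$. Since $\varphi$ is zero on $A$,
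$$
\varphi=-\sum_{I\neq\varnothing}(-1)^{|I|}\varphi Q_I.
$$
For $t\in W$ put $\Delta_I(t)=\sum_{i\in I}(\ad t)_i$, and define operators on $\mathrm{Hom}(L^{\otimes(c+1)},L)$ by
$$
T_I(t)f=(\ad t)f-f\Delta_{\bar I}(t),\qquad S_I(t)f=f\Delta_I(t),
$$
where $\bar I$ is the complement of $I$. Then $S_I=T_I-T_\varnothing$ and $T_\varnothing(t)\varphi=0$. If an operator $g$ acts only on the arguments in $I$, then $T_I(t)(\varphi gQ_I)=\varphi\Delta_I(t)gQ_I$. As $W$ acts nilpotently on $B$, a power of $T_I(W)$ annihilates $\varphi Q_I$.

Expand a high power of $\prod_{I\neq\varnothing}S_I(W)$. Each term has many factors from $T_\varnothing(W)$ or many factors from every $T_I(W)$, $I\neq\varnothing$. By Lemma 6, in both cases it annihilates $\varphi$. The lemma is proved.

{\bf Lemma 8.} (1) A multilinear Lie monomial with all arguments marked by $W$ vanishes at every weighting whose weights span a space of dimension greater than $c$.\\
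(2) Let $P=\mathbb Q$. The monomial $[x_{2c+1},\ldots,[x_1,v]\ldots]$, with the $x_i$ marked by $W$ and $v$ unmarked, vanishes at every weighting by positive elements of an ordered vector space.

{\bf Proof.} (1) We show by induction on $i\leq c$ that the monomial is a linear combination of terms $\pi[m_i,\ldots,[m_1,m_0]\ldots]$ of the following kind. The $m_j$ are monomials with linearly independent weights, $\pi$ is a product of operators $\ad m$ for monomials $m$, and the weights of all these monomials span the original space.

For $i=0$ take for $m_0$ a variable of non-zero weight. If $i<c$, then some factor of $\pi$ has weight outside the span of the weights of $m_0,\ldots,m_i$. Move the rightmost such factor to the right end of $\pi$. The commutators that appear have the same weight modulo this span, and we move them in the same way. This gives $m_{i+1}$. For $i=c$ we apply Lemma 7, (W1) and (W2).

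(2) Otherwise mark $v$ and apply (W3). We get a weighting at which the monomial does not vanish and in which no non-trivial non-negative combination of the weights of the $x_i$ is zero. Order the space of weights so that these weights are positive. Let $s_i$ be the weight of $v_i=[x_i,\ldots,[x_1,v]\ldots]$. If $s_{c+1}>0$, then Lemma 7 applies to $v_{c+1},x_{c+2},\ldots,x_{2c+1}$. Otherwise $s_c<0$, and it applies to $v,x_1,\ldots,x_c$. In both cases we have a contradiction.

Consider multilinear Lie monomials $y:L^{\otimes n}\to L$, with $r$ arguments marked by $W$ and $s$ arguments marked by $Z$, that do not vanish on
$$
\Theta_0=(P^r\setminus0)\sqcup(P^s\setminus0).
$$
A single unmarked variable is such a monomial. If we mark all arguments by $W$ instead and use (W3) and Lemma 8(1), we see that $r\leq c$. Similarly $s\leq c$. {\it From now on we fix such a monomial $y$ with $r+s$ maximal.}

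{\bf Lemma 9.} There is a finite set $\Omega\subset P^r$ such that, for every $j\geq0$, the monomial
$$
\psi_j=[x,[u_j,\ldots,[u_1,y]\ldots]],
$$
with $x$ marked by $W$ and the $u_i$ unmarked, vanishes on $\Theta_0\cup\{e_x-\gamma\mid\gamma\in\Omega\}$.

{\bf Proof.} By maximality, $\psi_j$ vanishes on the set of all non-zero vectors. Only finitely many of them are involved, so there is a suitable finite set $\Omega_j$ for each $j$. If $P$ is finite, we take $\Omega=P^r$.

Let $P=\mathbb Q$ and $\Omega=\bigcup_{j\leq4c}\Omega_j$. If the statement fails for $\psi_j$, mark the $u_i$ by $W$. By (W3), $\psi_j$ does not vanish at some weighting $\omega$ that is injective on $P^r$ and has $\omega(e_x)\notin\omega(\Omega)$. Order the space of weights. By the Poincar\'e-Birkhoff-Witt theorem, $\psi_j$ is a combination of terms $[x,\pi_0\pi_+\pi_-y]$. Here $\pi_0$, $\pi_+$, $\pi_-$ are products of operators $\ad m$ for monomials $m$ in the $u_i$ of zero, positive and negative weight respectively.

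If $\pi_+$ or $\pi_-$ has more than $2c$ factors, the term vanishes at $\omega$ by Lemma 8(2). Otherwise it is a combination of terms $\pi_0'[\pi_0''x,\pi_+\pi_-y]$, where $\pi_0''x$ has the same weight as $x$. These vanish at $\omega$ by the choice of $\Omega$. So $\psi_j$ vanishes at $\omega$, a contradiction.

Let $\Omega'\subset P^s$ be the analogous set for $Z$. We may assume that both sets contain 0. The Lie algebra $\fg=W^{\oplus r}\oplus Z^{\oplus s}$ acts on the marked arguments of $y$. A finite product of ideals $\fa_v$ with $v\in\Theta_0$ will be called a {\it denominator}.

{\bf Lemma 10.} There is a subquotient $X=X_1/X_2$ of the $\fg$-module $L^{\otimes n}$ such that $y(X_2)=0$, $\fg'X=0$ and $y(\fd X)\neq0$ for every denominator $\fd$.

{\bf Proof.} The module $X=L^{\otimes n}$ has all these properties except possibly $\fg'X=0$. If the image of $\fg$ in $\End(X)$ is not abelian, let $C$ be the last non-zero term of its lower central series. It is central and acts nilpotently. Take the largest $i$ such that $y(\fd C^iX)\neq0$ for all $\fd$, and choose $\fd_0$ with $y(\fd_0C^{i+1}X)=0$. Replace $X$ by $\fd_0C^iX/\fd_0C^{i+1}X$. This preserves the other properties and lowers the class of the image of $\fg$.

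\section{Construction of the gradings}

Let $\Lambda$ be the symmetric algebra of $\fg/\fg'$, so that $X$ is a $\Lambda$-module. We now regard the $\fa_v$ and the denominators as ideals of $\Lambda$. Fix denominators $\fd_1\supset\fd_2\supset\ldots$ such that every denominator contains one of them. Consider the Lie algebra $G=L\otimes\Lambda$. Let $G_j$ consist of all $\sum x_i\otimes\rho_i$ such that
$$
\sum_i[x_i,\pi y(\rho_i\xi)]=0
$$
for all $\xi\in X$ and all products $\pi$ of at most $j$ inner derivations of $L$. These are $\Lambda$-submodules, $G_{j+1}\subset G_j$ and $[G,G_{j+1}]\subset G_j$.

The algebra $\Lambda\otimes U(W)$ acts on $G$. It also acts on $\End_\Lambda(G)$ by $t\cdot f=[\ad t,f]$. Let $\cW$ be its quotient by a power of the ideal generated by $W'$ that acts as zero in both cases. Lemma 6 applies to $\cW$. For $\gamma\in P^r$ and $t\in W$ let $\gamma(t)\in\Lambda$ be the image of $(\gamma_1t,\ldots,\gamma_rt)$. Let $\fp_\gamma$ be the ideal of $\cW$ generated by all $t-\gamma(t)$, and put $\fp=\prod_{\gamma\in\Omega}\fp_\gamma$. Define $\cZ$, $\fq_\alpha$ and $\fq$ in the same way from $Z$ and $\Omega'$. By Lemmas 9 and 6, for every $j$ there is $N$ with
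\begin{equation}\label{alg}
\fd_N\fp^NG+\fd_N\fq^NG\subset G_j.
\end{equation}
Thus $W$ has finitely many eigenvalues, up to denominators and up to the $G_j$. To make this exact we pass to sequences. The construction borrows from Martindale rings of quotients and from almost ring theory \cite{GR}.

{\bf Definition.} A family of subsets $V_{n,N}\subset G$, descending in $N$, is {\it negligible} if for every $j$ there is $N$ such that $\fd_NV_{n,N}\subset G_j$ for almost all $n$. The family may be independent of $n$ or of $N$.

Negligible families are closed under finite sums, $\Lambda$-spans and brackets with $G$. They are also closed under the action of $\cW$ and of $\cZ$. Indeed, modulo $\fp^N$ the algebra $\cW$ is spanned over $\Lambda$ by products of boundedly many elements of $W$, and we can use (\ref{alg}). Moreover, a sequence of non-empty sets $V_n$ is negligible if every sequence of elements $g_n\in V_n$ is negligible. Otherwise, for some $j$ we could choose $n_1<n_2<\ldots$ and elements with $\fd_Ng_{n_N}\not\subset G_j$.

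Let $H$ be the quotient of $G^{\mathbb N}$ by the ideal of negligible sequences. It is a Lie algebra over $\tilde\Lambda=\Lambda^{\mathbb N}$, and sequences from $\cW$ and $\cZ$ act on it. We have $H=\tilde A+\tilde B$, where $\tilde A$ and $\tilde B$ are the images of $(A\otimes\Lambda)^{\mathbb N}$ and $(B\otimes\Lambda)^{\mathbb N}$. Both have class at most $c$.

Let $\fm\subset\tilde\Lambda$ be the ideal of all $\varepsilon$ such that, for each $N$, $\varepsilon_n\in\fd_N$ for almost all $n$. The algebra $H$ is {\it torsion-free}, in the sense that $\fm h=0$ implies $h=0$. Indeed, if $h\neq0$, then for some $j$ there are $n_1<n_2<\ldots$ with $\fd_N^2h_{n_N}\not\subset G_j$. Choose $\varepsilon_{n_N}\in\fd_N$ with $\fd_N\varepsilon_{n_N}h_{n_N}\not\subset G_j$, and let the other terms be zero. Then $\varepsilon h\neq0$.

For $\gamma\in P^r$ let $H_\gamma$ consist of all $h\in H$ for which the family $\fp_\gamma^Nh_n$ is negligible.

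{\bf Proposition 2.} (1) $[H_\gamma,H_\delta]\subset H_{\gamma+\delta}$ and $\tilde B\subset H_0$.\\
(2) The sum of the $H_\gamma$ is direct and contains $\fm H$, and $H_\gamma=0$ for $\gamma\notin\Omega$.\\
(3) If $u_n\in W^nL$ for all $n$, then $\fm u\subset\sum_{\gamma\neq0}H_\gamma$.

{\bf Proof.} (1) By the Leibniz rule and Lemma 6,
$$
\fp_{\gamma+\delta}^{2N+K}[g,g']\subset\cW\big([\fp_\gamma^Ng,G]+[G,\fp_\delta^Ng']\big).
$$
Also $\fp_0^c(B\otimes\Lambda)=0$.

(2) Put $\hat\fp_\gamma=\prod_{\delta\in\Omega\setminus\{\gamma\}}\fp_\delta$. We have $\fa_{\gamma-\delta}\subset\fp_\gamma+\fp_\delta$. Multiply these inclusions over all pairs of distinct elements of $\Omega$. Every term on the right contains all the $\fp_\gamma$ except at most one. So, by Lemma 6, for every $M$ the sum $\sum_\gamma\hat\fp_\gamma^M$ contains a denominator. Hence every $\varepsilon\in\fm$ can be written as
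\begin{equation}\label{part}
\varepsilon=\sum_{\gamma\in\Omega}e_\gamma,\qquad e_{\gamma,n}\in\hat\fp_\gamma^{M(n)},\quad M(n)\to\infty.
\end{equation}
By (\ref{alg}) and Lemma 6, $e_\gamma H\subset H_\gamma$. Also $e_\gamma H_\delta=0$ for $\delta\in\Omega\setminus\{\gamma\}$, so $e_\gamma$ acts on $H_\gamma$ as $\varepsilon$. Since $H$ is torsion-free, the sum over $\Omega$ is direct. It contains $\fm H$ by (\ref{part}). The same argument works for any larger finite set, and this gives $H_\gamma=0$ for $\gamma\notin\Omega$.

(3) The sequence $e_{0,n}u_n\in\hat\fp_0^{M(n)}\fp_0^nG$ is negligible. The proposition is proved.

In the same way $Z$ gives subspaces $H^\alpha$, $\alpha\in P^s$, with $\tilde A\subset H^0$. Let $\mathcal R$ be the ring of $\tilde\Lambda$-linear maps $\fm^NH\to H$, $N\geq0$, where two maps are identified if they agree on some $\fm^{N'}H$. It is torsion-free and contains $\End_{\tilde\Lambda}(H)$.

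Choose injective $P$-linear maps $\lambda:P^r\to k$ and $\lambda':P^s\to k$. Define $w,z\in\mathcal R$ as the multiplications by $\lambda(\gamma)$ on $H_\gamma$ and by $\lambda'(\alpha)$ on $H^\alpha$. They are annihilated by polynomials over $k$ without multiple roots. For $\varepsilon\in\fm$, the map $\varepsilon w=\sum\lambda(\gamma)e_\gamma$ is a derivation of $H$ that annihilates $\tilde B$ and is given by a sequence from $\cW$. Similarly, $\varepsilon z$ is a derivation that annihilates $\tilde A$.

{\bf Lemma 11.} $\fm^3[z,w]\subset\ad H$.

{\bf Proof.} Let $\varepsilon,\varepsilon',\varepsilon''\in\fm$, and let $\delta=\varepsilon'w$ be given by $\delta_n\in\cW$. Put $\Omega^*=\Omega'-\Omega'$ and $\fq_*=\prod_{\alpha\in\Omega^*}\fq_\alpha$. For $t\in Z$ and $f\in\End_\Lambda(G)$ we have
$$
\big(t-(\alpha-\alpha')(t)\big)\cdot f=(t-\alpha(t))f-f(t-\alpha'(t)).
$$
Apply one such operator for each pair $\alpha,\alpha'\in\Omega'$. In every resulting term, all $\alpha$ occur on the left of $f$ or all $\alpha'$ occur on the right. So for every $N$ there is $N'$ with
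\begin{equation}\label{bimod}
\fq_*^{N'}\cdot f\subset\fq^Nf\cZ+\cZ f\fq^N.
\end{equation}

Write $\varepsilon=\sum_{\alpha\in\Omega^*}e_\alpha$ as in (\ref{part}), now in $\cZ$, and put $f_n=e_{0,n}\cdot\delta_n\in\cZ\cW\cZ$. This sequence defines an operator $f$ on $H$. By (\ref{bimod}) and (\ref{alg}), the family $(\fq_0^N\cdot f_n)G$ is negligible. Iterating the equality
$$
(t-\alpha(t))f_n(g)=(t\cdot f_n)(g)+f_n\big((t-\alpha(t))g\big),
$$
we see that $f$ preserves every $H^\alpha$. Hence $[z,f]=0$.

Since $\delta$ is a derivation of $H$, the sets $V_n$ of all elements $\delta_n[g,g']-[\delta_ng,g']-[g,\delta_ng']$ form a negligible sequence. For $t\in Z$, the map $t\cdot\delta_n+\ad(\delta_nt)$ takes values in $V_n$. For almost all $n$ we have $\varepsilon_n-e_{0,n}\in\fq_0=\cZ Z$, and the action of $\cZ$ preserves $\ad G$. Therefore $(\varepsilon_n-e_{0,n})\cdot\delta_n$ is the sum of some $\ad h_n$ and a map with values in $\cZ V_n$. Thus $\varepsilon\delta=f+\ad h$, and
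$$
\varepsilon''\varepsilon\varepsilon'[z,w]=[\varepsilon''z,\ad h]=\ad(\varepsilon''z(h)).
$$
The lemma is proved.

Let $\ff\subset\mathcal R$ be the Lie algebra over $k$ generated by $z$ and $w$.

{\bf Lemma 12.} If $\mathrm{char}\,k\neq2$, then for some $N$ the set $\fm^N\ff'H$ generates a solvable ideal of $H$.

{\bf Proof.} First we check the conditions of Lemma 4. The operators $\ad z$ and $\ad w$ are diagonalizable on $\mathcal R$ with finitely many eigenvalues. The elements $x\in\mathcal R$ with $\fm^Nx\subset\ad H$ for some $N$ form a Lie algebra normalized by $z$ and $w$. By Lemma 11 it contains $\ff'$. So for $x\in\ff'$ and $\varepsilon\in\fm^N$ we can write
\begin{equation}\label{split}
\varepsilon x=a+b,\qquad a\in\ad\tilde A,\quad b\in\ad\tilde B.
\end{equation}
Here $[a,z]=0$ and $[b,w]=0$, so $[b,z]=\varepsilon[x,z]$. Thus for every Lie polynomial $u$ in $z,w$, the element $[b,u]$ is $\varepsilon$ times the formal value of $D_x$ on $u$. Since $\mathcal R$ is torsion-free, $D_x$ is well defined on $\ff$, and
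$$
[b,u]=\varepsilon D_xu,\qquad[a,u]=\varepsilon E_xu.
$$
For the same reason, commutators of length $c+1$ in the $D_x$, $x\in\ff'$, are zero. Also $D_z=0$, and $D_w=\ad w$ commutes with all $D_x$. The $E_x$ are treated symmetrically. By Lemma 4 it is enough to prove the following: if $x\in\ff'$ and $E_xx=x$, then some $\fm^{N'}xH$ lies in an abelian ideal of $H$.

For such an $x$, every decomposition (\ref{split}) satisfies $[a,x]=\varepsilon x$. Put $C=\ad\tilde A\cap\ad\tilde B$. Then $C^cH=0$, and $C$ commutes with $z$ and $w$, hence with $x$. It follows that $[a,C]=[b,C]\subset C$. For two decompositions we get $[a,a']=[b,b']\in C$. So the operators $a$ form a nilpotent Lie algebra, and Lemma 6 applies to the algebra generated by them and $\tilde\Lambda$. Let $\fs_i$, $i=0,1,2$, be its ideal generated by all $a-i\varepsilon$.

On $M=C^jH/C^{j+1}H$ the operator $a$ depends only on $\varepsilon$, and this dependence is $\tilde\Lambda$-linear. Consider the quotient of the category of $\tilde\Lambda$-modules by the Serre subcategory of modules annihilated by a power of $\fm$. In this quotient the multiplication $\fm^N\otimes_{\tilde\Lambda}M\to M$ is an isomorphism. So the maps $\varepsilon\otimes v\mapsto av$ and $\varepsilon\otimes v\mapsto\varepsilon xv$ define endomorphisms $\mathbf a$ and $\mathbf x$ of $M$, and $[\mathbf a,\mathbf x]=\mathbf x$. The object $M$ is the sum of the images of $C^j\tilde A$ and $C^j\tilde B$. These are annihilated by $\mathbf a^c$ and $(\mathbf a-\mathbf x)^c$ respectively.

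A small $k$-linear abelian category has an exact faithful functor to vector spaces, by the embedding theorem \cite{Mi}. So Lemma 5 gives $\mathbf a^c(\mathbf a-1)^c=0$. This means that all products
$$
a_1\cdots a_c(a'_1-\varepsilon'_1)\cdots(a'_c-\varepsilon'_c),
$$
multiplied by a fixed power of $\fm$, map $C^jH$ to $C^{j+1}H$. Since $C^cH=0$ and $H$ is torsion-free, Lemma 6 shows that $\fs_0^l\fs_1^l=\fs_1^l\fs_0^l=0$ for some $l$.

Let $T_i$ be the set of elements of $H$ annihilated by a power of $\fs_i$. For $i\neq j$ we have $\fs_i+\fs_j\supset\fm^N$. Hence $T_0=\ker\fs_0^l$, $T_1=\ker\fs_1^l$, $T_2=0$, and $T_0+T_1\supset\fm^{2lN}H$. In particular, $H/T_1$ is torsion-free. Since the $a$ are derivations, $[T_0,T_1]\subset T_1$ and $[T_1,T_1]\subset T_2=0$. So $T_1$ is an abelian ideal. Finally, $[a,x]=\varepsilon x$ gives $\fm^NxT_0\subset T_1$ and $\fm^NxT_1\subset T_2=0$. The lemma is proved.

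Now we return to $L$.

{\bf Proposition 3.} (1) If $\mathrm{char}\,k\neq2$, then for some $m$ and $n$ the space $Y_n^{(m)}$ has a non-zero centralizer in $L$, where $Y_n=[[L,Z^nL],[L,W^nL]]$.\\
(2) If $\mathrm{char}\,k=2$, then for some $n$ and some non-zero multilinear Lie polynomial $f$ over $P$, the span of the values of $f$ on $[L,W^nL]$ has a non-zero centralizer in $L$.

{\bf Proof.} (1) Let $I$ be the ideal from Lemma 12, with $I^{(m)}=0$. It is invariant under $\fm z$ and $\fm w$. Let $\bar I$ be the ideal of all $h$ with $\fm^Nh\subset I$ for some $N$. Then $\bar I^{(m)}=0$.

In this paragraph all equalities are taken modulo $I$, after multiplication by a suitable power of $\fm$. The operator $wz$ is zero on $\tilde A$ and equals $[w,z]$ on $\tilde B$. So $wz=0$, and similarly $zw=0$. Take $u\in H^\alpha$ and $v\in H_\gamma$ with $\alpha\neq0$, $\gamma\neq0$. Then $wu=0$ and $zv=0$, and therefore
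$$
0=wz[u,v]=\lambda'(\alpha)\lambda(\gamma)[u,v].
$$

Thus the subalgebras generated by $\sum_{\alpha\neq0}H^\alpha$ and by $\sum_{\gamma\neq0}H_\gamma$ commute modulo $\bar I$. By Proposition 2, the ideal $\bar I$ contains every sequence
$$
[[g_n,u_n],[g'_n,v_n]],\qquad g_n,g'_n\in L,\quad u_n\in Z^nL,\quad v_n\in W^nL.
$$
Suppose that all $Y_n^{(m)}$ have zero centralizers. Since $y(\fd_nX)\neq0$, for every $n$ there is a value $h_n$ of the $m$-th derived word on elements of this form that does not commute with $y(\fd_nX)$. Then $\fd_nh_n\not\subset G_0$ for all $n$, so $h\neq0$ in $H$. But $h\in\bar I^{(m)}=0$, a contradiction.

(2) The algebra $\hat H=\bigoplus H_\gamma$ is graded by the finite group $P^r$ and contains $\tilde B$. So $\hat H=(\tilde A\cap\hat H)+\tilde B$ and $H_0=A_0+\tilde B$, where $A_0=\tilde A\cap H_0$. Hence $A_0$ acts nilpotently on $H_*=\sum_{\gamma\neq0}H_\gamma\cong(\tilde A\cap\hat H)/A_0$. Then it acts nilpotently on the ideal $T=H_*+[H_*,H_*]$ of $\hat H$, and so on the quotient $\bar H\subset\End(T)$ of $\hat H$ by the centralizer of $T$. By Corollary 1, the zero component of the graded algebra $\bar H$ is solvable.

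Yu.A. Bahturin and M.V. Zaicev \cite{BZ} proved that a Lie algebra over any field, graded by a finite group, satisfies a non-trivial identity if its neutral component does. Applying this over $P$, we see that $\bar H$ satisfies a non-trivial multilinear identity. Hence so does $T$; call it $f$. By Proposition 2, $\fm^2[g,v]\subset T$ for all sequences $g_n\in L$, $v_n\in W^nL$. Since $H$ is torsion-free, $f$ vanishes on the elements $[g,v]$. We finish as in (1).

\section{The main theorems and descendent algebras}

{\bf Theorem 1.} For every $c$ there is a number $d=d(c)$ such that $2^dL^{(d)}=0$ for every Lie ring $L$ that is a sum of two subrings of nilpotency class at most $c$. In particular, if $L$ is an algebra over a field of characteristic different from 2, then it is solvable of derived length at most $d$.

{\bf Proof.} It is enough to prove this for the free ring $\mathcal F$ of $\mathcal V_c$. If it fails, then Lemma 1 applies to the family $S_d=2^d\mathcal F^{(d)}$ and gives a critical ring $L$. If the $p$-torsion of $L$ is non-zero for a prime $p$, then $pS_d=0$ in $L$ for some $d$. Then $p\neq2$, since $2S_d\supset S_{d+1}\neq0$. Also $pL$ centralizes $S_d$, so $pL=0$. Thus $L$ embeds in $L\otimes k$ for an algebraically closed field $k$ of characteristic different from 2. A subgroup with zero centralizer in $L$ has zero centralizer in $L\otimes k$.

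By Proposition 1, neither $A$ nor $B$ acts nilpotently on $L$. Let $Z$ and $W$ be the last terms of their derived series that do not act nilpotently. By repeated use of Lemma 2, for every $m$ the subgroups $Y_n^{(m)}$ form an ideal chain whose terms have zero centralizers. This contradicts Proposition 3(1) for $L\otimes k$. The theorem is proved.

{\bf Example 1} (\cite{Pe}; see \cite{Z16,LNG}). Let $L$ be the Lie algebra of characteristic 2 with basis $e,f,h,u,v$ and non-zero products
$$
[e,f]=[u,v]=h,\qquad[e,h]=[f,u]=e,\qquad[f,h]=[e,v]=f.
$$
It is the sum of the abelian subalgebra $\langle h+e+u,\,h+f+v\rangle$ and the subalgebra $\langle u,h,v\rangle$ of class 2, and $L'=L''\neq0$. So the power of 2 cannot be removed from Theorem 1.

{\bf Theorem 2.} For every $c$ there is a non-trivial multilinear identity over $\mathbb F_2$ that holds in all Lie algebras of characteristic 2 that are sums of two subalgebras of class at most $c$. Consequently, over any field, a sum of two nilpotent Lie algebras satisfies a non-trivial identity and contains no non-abelian free subalgebra.

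{\bf Proof.} Let $\mathcal F$ be free in the subvariety of $\mathcal V_c$ given by $2x=0$. Suppose that there is no such identity. Then Lemma 1 applies to the ideals $g(\mathcal F)$ spanned by the values of non-zero multilinear Lie polynomials $g$ over $\mathbb F_2$. Let $L$ be the critical quotient. Choose $Z$ and $W$ as in Theorem 1, and put $V_n=[L,W^nL]$. By Proposition 3(2), for some $f\neq0$ a term of the ideal chain $f(V_n,\ldots,V_n)$ has a non-zero centralizer. By Lemma 2, $f(V_n,\ldots,V_n)=0$ for large $n$.

The set of all $u$ such that $f(u,V_n,\ldots,V_n)=0$ for some $n$ is a non-zero $\Sigma$-ideal. So it contains some $g_1(L)$. Since $g_1(L)$ is of finite type, $f(g_1(L),V_n,\ldots,V_n)=0$ for a single $n$. Repeating this for the other arguments, we get $f(g_1(L),\ldots,g_l(L))=0$. But $f(g_1,\ldots,g_l)$, with the $g_i$ in disjoint sets of variables, is a non-zero multilinear polynomial. This contradicts the choice of $L$. In the other characteristics the last statement follows from Theorem 1.

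{\bf Corollary 2.} Let $\fg$ be a Lie algebra over a field of characteristic different from 2.\\
(1) If $\fg$ has a Rota-Baxter operator of weight 1 whose descendent algebra is nilpotent of class $c$, then $\fg^{(d(c))}=0$.\\
(2) If $\fg$ has a post-Lie product such that the bracket $\{x,y\}=x\cdot y-y\cdot x+[x,y]$ is nilpotent of class $c$, then $\fg^{(d(c)+1)}=0$.\\
In characteristic 2, under either assumption, $\fg$ satisfies a non-trivial identity.

{\bf Proof.} In (1) we have $\fg=R(\fg)+(R+id)(\fg)$. In (2) let $\ell_x(y)=x\cdot y$. The maps $x\mapsto\ell_x$ and $x\mapsto\ell_x+\ad x$ are homomorphisms from $(\fg,\{,\})$ to the derivation algebra of $\fg$. The sum of their images is a subalgebra containing $\ad\fg$. It remains to apply Theorems 1 and 2.

{\bf Remark.} A Rota-Baxter operator on a cocommutative Hopf algebra, in the sense of \cite{G}, restricts to a Rota-Baxter operator on the Lie algebra of primitive elements. The descendent algebra of this restriction is the Lie algebra of primitive elements of the descendent Hopf algebra. So Corollary 2 applies to these two Lie algebras.

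{\bf Corollary 3.} Let a finite $p$-group of class less than $p$ be a product of two subgroups $A$ and $B$ of class at most $c$. Then its derived length is at most $d(c)$.

{\bf Proof.} We may assume that $p$ is odd. The Lazard correspondence \cite{Kh} turns the group into a Lie ring $L$ on the same set. It turns subgroups into subrings and preserves class and derived length. Since $|A+B|=|A||B|/|A\cap B|=|L|$, we have $L=A+B$, and Theorem 1 applies.

\end{document}
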